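\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\ol}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Strong asymptotics with merging Fisher--Hartwig singularities\\ in orthogonal, symplectic and $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, averages over the orthogonal and symplectic groups for positive symbols with any number of Fisher--Hartwig singularities. The result is uniform in the positions of the singularities, which may merge with each other and with $\pm1$ at arbitrary rates. The multiplicative constant, left open by Claeys, Glesner, Minakov and Yang, is expressed through two Fredholm determinants with Bessel kernels. We allow the largest range of exponents for which such a uniform statement can hold, and we treat the Jacobi and circular ensembles for every $\beta>0$. As a consequence, we find the leading coefficient of the supercritical moments of moments of the characteristic polynomial.
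\end{abstract}

\section{Introduction}

Let $\beta>0$ and $a,b>-1$. The Jacobi ensemble is the distribution on $[0,\pi]^n$ with density proportional to
\begin{equation}\label{jacobi}
\prod_{j<k}|\cos\theta_j-\cos\theta_k|^\beta\prod_{j=1}^n\varpi(\theta_j),\qquad \varpi(\theta)=|1-e^{i\theta}|^{2a+1}|1+e^{i\theta}|^{2b+1}.
\end{equation}
For $\beta=2$, it describes the free eigenangles of a Haar distributed matrix in $\mathbb O^+_{2n}$ if $a=b=-\frac12$, in $\mathbb O^-_{2n+2}$ or $\mathrm{Sp}_{2n}$ if $a=b=\frac12$, and in $\mathbb O^\pm_{2n+1}$ if $a=-b=\pm\frac12$. We also consider the circular ensemble, with density proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$ on $[0,2\pi)^n$, for which we set $\varpi=1$. In both cases we study
\[
\E_n[g]=\E\prod_{j=1}^n g(e^{i\theta_j})
\]
as $n\to\infty$, for a non-negative symbol $g$ with root and jump singularities whose positions may depend on $n$. For the classical groups, these averages are Toeplitz+Hankel and Toeplitz determinants.

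\paragraph{Asymptotics for the classical groups.}
For fixed singularities, the asymptotics are given by Deift, Its and Krasovsky \cite{DIK}. In the unitary group, the emergence of one singularity \cite{CIK} and the merging of two \cite{CK} are described by Painlev\'e V transcendents. For any number of merging singularities, Fahs \cite{Fahs} obtained asymptotics up to a factor $e^{\mathcal O(1)}$; see also \cite{BD}.

Claeys, Glesner, Minakov and Yang \cite[Theorem 2.2]{CGMY} proved the corresponding result in the orthogonal ensembles. It requires non-negative root exponents and again contains an undetermined factor $e^{\mathcal O(1)}$. Forkel and Keating \cite{FK} computed this factor for two conjugate pairs of singularities away from $\pm1$, and a single singularity near a hard edge is related to Painlev\'e III \cite{FW,ZXZ}. The evaluation of the factor in general is stated as an open problem in \cite[Remark 2.4]{CGMY}. Our goal is to solve this problem, and to do so for all $\beta$.

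\paragraph{Asymptotics for general $\beta$.}
Forrester and Frankel \cite{FF} conjectured a Fisher--Hartwig formula for the circular ensemble. For non-negative root exponents, Assiotis and Najnudel \cite{AN} proved a uniform upper bound, and described a single group of singularities at distances $\mathcal O(1/n)$ by a stochastic zeta function. Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} recently proved the formula itself, with a polynomial error term. They treat fixed singularities with all integrable root exponents, including jumps and an analytic background. They also treat root singularities at distances much larger than $1/n$, if the negative exponents have sum larger than $-2$. These papers concern the circular ensemble only. In the Jacobi ensemble with general $\beta$, we are aware only of results for even integer powers of the characteristic polynomial \cite{SF}.

\paragraph{Method.}
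We view the singularities as charges in the unit disk. A loop equation shows that a group of nearby charges can be neutralized by opposite charges placed slightly deeper in the disk, at an explicit cost, provided that all groups are allowed to drift along the circle. Once neutralized, each group only interacts with the eigenvalues near it. This reduces the problem to the local statistics of the unperturbed ensemble.

Loop equations were used for Szeg\H o-type theorems by Johansson \cite{J}, and our moment bound follows an idea of Bourgade, Mody and Pain \cite{BMP}. The splitting of a singularity into a local and a smooth part, combined with loop equations, appears for $\beta=2$ in the work of Bourgade and Falconet \cite{BF}. For the local statistics we use the Pr\"ufer phases of \cite{KN,KS,K}.

\paragraph{Outline.}
The results are stated in Section \ref{s:results}. Section \ref{s:loop} deals with charges inside the disk, and Section \ref{s:bounds} with bounds for charges on the circle. In Section \ref{s:local} we prove that the local statistics at distant points are asymptotically independent. We prove the two theorems in Section \ref{s:proofs}, and treat the moments of moments in Section \ref{s:mom}.

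\section{Statement of results}\label{s:results}

\subsection{Symbols with merging Fisher--Hartwig singularities}
We set
\[
N=2n,\quad q_+=2a+1-\tfrac\beta2,\quad q_-=2b+1-\tfrac\beta2\quad\text{(Jacobi)},\qquad N=n,\quad q_\pm=0\quad\text{(circular)},
\]
and $\sigma=n/N$, $r=e^{-1/N}$. Let $V(z)=\sum_kV_kz^k$ be analytic near the unit circle and real on it. Let $u_1,\dots,u_m\in\mathbb C$, and let $t_1,\dots,t_m$ lie in the closed upper half plane $\mathbb H$. In the Jacobi case we assume that $V_k=V_{-k}$ and $0\le\Re t_j\le\pi$, and we take, with principal branches,
\begin{equation}\label{symbol}
g(e^{i\theta})=e^{V(e^{i\theta})}\prod_{j=1}^m\left|(1-e^{i(t_j-\theta)})^{u_j}(1-e^{i(t_j+\theta)})^{u_j}\right|.
\end{equation}
In the circular case we omit the factors $(1-e^{i(t_j+\theta)})^{u_j}$, and we assume, as we may after a rotation, that $0\le\Re t_j\le2\pi-1/m$.

For real $t_j$, \eqref{symbol} is the symbol of \cite{CGMY}, with $u_j=2(\alpha_j-\beta_j)$ in terms of the root and jump parameters $\alpha_j\in\mathbb R$, $\beta_j\in i\mathbb R$. Small non-zero values of $\Im t_j$ describe emerging singularities. If $c_k$ are the Fourier coefficients of $\log g$, we define
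\begin{equation}\label{Zn}
\Z_n[g]=\exp\Big(nc_0+\frac{2\sigma}\beta\sum_{k\ge1}kr^{2k}|c_k|^2-\frac1\beta\sum_{k\ge1}\big(q_++(-1)^kq_-\big)r^kc_k\Big).
\end{equation}
This is the strong Szeg\H o formula, applied to $g$ smoothed on the scale $1/N$. In the Jacobi case, with $z_j=e^{it_j}$ and $V=0$, it equals
\begin{equation}\label{Zexplicit}
\prod_j\Big|(1-rz_j)^{q_+u_j}(1+rz_j)^{q_-u_j}\Big|^{-\frac1\beta}\prod_{j,k}\Big|(1-r^2z_jz_k)^{u_ju_k}(1-r^2z_j\bar z_k)^{u_j\bar u_k}\Big|^{-\frac1{2\beta}}.
\end{equation}

Write $\|u\|_-=\sum_j\max(0,-\Re u_j)$. We call a vector $u$ \emph{admissible} if $\|u\|_-<1$, and \emph{$a$-admissible} if $\|u\|_-<\min(1,1+a)$.

Consider a partition of $\{1,\dots,m\}$ into possibly empty blocks $I_+,I_-,I_1,\dots,I_p$, where $I_\pm=\emptyset$ in the circular case. Its \emph{separation} $d$ is the infimum of the numbers $|t_j-t_k|$ with $j,k$ in different blocks and, in the Jacobi case, of $|t_j|$ with $j\notin I_+$ and $|\pi-t_j|$ with $j\notin I_-$. Nothing is assumed about the distances within a block. We write $t_I=(t_j)_{j\in I}$, and similarly $u_I$.

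\begin{theorem}\label{main}
There exist positive continuous functions $\T(x;u)$, for $x_j\in\mathbb H$ and $u$ admissible, and $\T_a(x;u)$, for $x_j\in\mathbb H$, $\Re x_j\ge0$ and $u$ $a$-admissible, with the following properties. They depend only on $\beta$ and on $(\beta,a)$ respectively, and their logarithms are bounded in $x$, locally uniformly in $u$. If $u_{I_+}$ is $a$-admissible, $u_{I_-}$ is $b$-admissible, and $u_{I_1},\dots,u_{I_p}$ are admissible, then
\begin{equation}\label{mainformula}
\E_n[g]=\Z_n[g]\;\T_a(Nt_{I_+};u_{I_+})\;\T_b\big(N(\pi-\bar t_{I_-});\bar u_{I_-}\big)\prod_{l=1}^p\T(Nt_{I_l};u_{I_l})\;(1+o(1))
\end{equation}
as $n\to\infty$ and $nd\to\infty$, where empty blocks contribute a factor $1$. This holds uniformly in $t_1,\dots,t_m$, for $u$ in compact subsets of the allowed region, and for $V$ bounded in a fixed annulus.
\end{theorem}

\begin{remark}
The conditions on $u$ cannot be weakened. If they fail for a block, then $\E_n[g]$ is infinite when the singularities of that block with $\Re u_j<0$ are placed together, at a point of the circle or at the corresponding edge, and the others elsewhere.
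\end{remark}

\subsection{The multiplicative constant}
In the Jacobi ensemble, the points $N\theta_j$ converge to the hard edge process with parameter $a$ (see \cite{RR,HM}, or Proposition \ref{local} below). For $\beta=2$, this process is determinantal with the Bessel kernel \cite[Chapter 7]{F}
\[
\mathsf K_a(v,v')=\sqrt{vv'}\int_0^{1/2}J_a(sv)J_a(sv')\,s\,ds,\qquad v,v'>0.
\]
By Selberg's integral \cite[Chapter 4]{F}, the average $S_n(A)=\E\prod_j(2-2\cos\theta_j)^A$ is given by
\[
S_n(A)=4^{nA}\prod_{k=0}^{n-1}\frac{\Gamma(a+A+1+\frac{k\beta}2)\,\Gamma(a+b+2+\frac{(n+k-1)\beta}2)}{\Gamma(a+1+\frac{k\beta}2)\,\Gamma(a+b+A+2+\frac{(n+k-1)\beta}2)}.
\]
We define the constants
\begin{align*}
D_\beta(a,A)&=\lim_{n\to\infty}2^{A(A+q_-)/\beta}(2n)^{-A(A+q_+)/\beta}S_n(A),\\
C_\beta(u)&=\lim_{n\to\infty}n^{-|u|^2/2\beta}\prod_{k=0}^{n-1}\frac{\Gamma(1+\frac{k\beta}2)\,\Gamma(1+\Re u+\frac{k\beta}2)}{|\Gamma(1+\frac u2+\frac{k\beta}2)|^2}.
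\end{align*}
In terms of Barnes' $G$-function,
\[
D_2(a,A)=\frac{(2\pi)^{A/2}}{2^{A^2/2+2aA}}\,\frac{G(1+a)}{G(1+a+A)},\qquad C_2(u)=\frac{|G(1+u/2)|^2}{G(1+\Re u)}.
\]

\begin{theorem}\label{constant}
Let $A=\sum_j\Re u_j$, and let $\phi(v)=\prod_j|(1-x_j^2/v^2)^{u_j}|$ for $v>0$, with arguments in $[-\pi,0]$. Let $(v_k)$ be the hard edge process with parameter $a+A$. Then
\begin{equation}\label{Ta}
\T_a(x;u)=D_\beta(a,A)\,e^{Q(x;u)}\;\E\prod_k\phi(v_k),
\end{equation}
where
\begin{multline*}
Q(x;u)=-\frac12\Im\sum_ju_jx_j+\frac{q_+}\beta\Re\sum_ju_j\log(1-ix_j)\\
+\frac1{2\beta}\Re\sum_{j,k}\Big[u_ju_k\log\big(1-\tfrac i2(x_j+x_k)\big)+u_j\bar u_k\log\big(1-\tfrac i2(x_j-\bar x_k)\big)\Big].
\end{multline*}
For $\beta=2$, the expectation in \eqref{Ta} is the Fredholm determinant $\det\big(I+(\phi-1)\mathsf K_{a+A}\big)$ on $L^2(0,\infty)$. Moreover, $\T(x;u)=\lim_{y\to+\infty}\T_a(x+y;u)$ for any $a\ge0$, and $\T(x;u)=2^{|u|^2/2\beta}C_\beta(u)$ for a single real $x$.
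\end{theorem}

Cutting at a longest gap gives a partition with $d\ge\pi/(m+1)$. This yields the following evaluation of the factor $e^{\mathcal O(1)}$ in \cite[Theorem 2.2]{CGMY}.

\begin{corollary}\label{groups}
In the Jacobi ensemble, let $\|u\|_-<\min(1,1+a,1+b)$. Given $0=t_0\le t_1\le\dots\le t_m\le t_{m+1}=\pi$, let $[t_k,t_{k+1}]$ be a longest gap. Uniformly over this entire region, as $n\to\infty$,
\[
\E_n[g]=\Z_n[g]\;\T_a\big((2nt_j)_{j\le k};(u_j)_{j\le k}\big)\;\T_b\big((2n(\pi-t_j))_{j>k};(\bar u_j)_{j>k}\big)\;(1+o(1)).
\]
For the orthogonal and symplectic groups, the factors $\T_a,\T_b$ are given by Bessel kernel determinants.
\end{corollary}

If we instead take blocks of size one, we can replace $r$ by $1$ in \eqref{Zn}, except in the factors $1-r^2z_j\bar z_j$. This gives the Fisher--Hartwig formula for the Jacobi ensemble.

\begin{corollary}
Let $\Re u_j>-1$, $0=t_0<t_1<\dots<t_m<t_{m+1}=\pi$, and $V_+(z)=\sum_{k\ge1}V_kz^k$. As $n\min_j(t_{j+1}-t_j)\to\infty$,
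\begin{multline*}
\E_n[g]\sim e^{nV_0+\frac1\beta\left(\sum_{k\ge1}kV_k^2-q_+V_+(1)-q_-V_+(-1)\right)}\prod_{j<k}\Big|(1-z_jz_k)^{u_ju_k}(1-z_j\bar z_k)^{u_j\bar u_k}\Big|^{-1/\beta}\\
\times\prod_jC_\beta(u_j)(2n)^{|u_j|^2/2\beta}\Big|e^{2u_jV_+(z_j)}(1-z_j)^{q_+u_j}(1+z_j)^{q_-u_j}(1-z_j^2)^{u_j^2/2}\Big|^{-1/\beta}.
\end{multline*}
\end{corollary}

In the circular ensemble, the same choice of blocks removes the restriction in \cite{CMNN} on the sum of the negative exponents, although it gives no rate of convergence.

\subsection{Moments of moments}
In the Jacobi ensemble, let $P_n(z)=\prod_j(z-e^{i\theta_j})(z-e^{-i\theta_j})$. This is the characteristic polynomial for $\mathbb O^+_{2n}$ and $\mathrm{Sp}_{2n}$. For $u>0$ and an integer $m\ge2$, define
\[
\mathrm{MoM}_n=\E\Big(\frac1\pi\int_0^\pi|P_n(e^{it})|^u\,dt\Big)^m.
\]
For these groups, the order of magnitude was found in \cite{CFK}. The supercritical leading coefficient was known for even $u$ \cite{ABK}, and the general case is raised in \cite{AN}. We may assume that $a\ge b$. Put $\varrho=u^2/2\beta$ and
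\[
e_\pm(k)=2\varrho k^2+(uq_\pm/\beta-1)k,\qquad e_0(k)=\varrho k^2-k+1.
\]

\begin{corollary}\label{mom}
\emph{(a)} If $e_+(m)>\max(e_0(m),m\varrho)$, then, with $(v_k)$ the hard edge process with parameter $a+mu$,
\[
\mathrm{MoM}_n\sim(1+1_{a=b})\,n^{-m}S_n(mu)\;\E\Big(\frac1{2\pi}\int_0^\infty\prod_k\Big|1-\frac{x^2}{v_k^2}\Big|^u dx\Big)^m.
\]
\emph{(b)} If $e_0(m)>\max(e_+(m),m\varrho)$, then, with $x_1=0$,
\[
\mathrm{MoM}_n\sim\frac{(2n)^{e_0(m)}}{\pi^m}\int_0^\pi\frac{(2\sin t)^{-\varrho m^2}\,dt}{(2\sin\frac t2)^{muq_+/\beta}(2\cos\frac t2)^{muq_-/\beta}}\int_{\mathbb R^{m-1}}\frac{\T(x;u,\dots,u)\,dx_2\cdots dx_m}{\prod_{j,k}|2-i(x_j-x_k)|^\varrho}.
\]
The expectation in \emph{(a)} and the integrals in \emph{(b)} are finite.
\end{corollary}

\subsection{Possible generalizations}
Like \cite{CGMY}, we treat only non-negative symbols, and the positivity is used throughout. Our argument does not give a rate in \eqref{mainformula}. For $\beta=2$, the kernel $\mathsf K_a$ is integrable and $\phi'/\phi$ is rational, so we expect $\T_a$ to be an isomonodromic tau function. We do not derive the corresponding differential equations here.

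\section{Charges inside the disk}\label{s:loop}

\subsection{The loop equation}
Let $\zeta_p=e^{i\vartheta_p}$, $p=1,\dots,N$, be the points $e^{i\theta_j}$ in the circular case and $e^{\pm i\theta_j}$ in the Jacobi case, and let
\[
L(z)=\sum_p\log(1-z\bar\zeta_p),\qquad W(z)=-L'(z)=\sum_p\frac1{\zeta_p-z}.
\]
A complex measure $\nu$ on the closed unit disk, which we think of as a distribution of charges, defines
\[
g_\nu(\zeta)=\exp\Re\int\log(1-w\bar\zeta)\,d\nu(w),\qquad Z(\nu)=\E_n[g_\nu]=\E\exp\Big(\sigma\Re\int L\,d\nu\Big).
\]
In the Jacobi case, all measures are assumed to be symmetric: a charge $u$ at $w$ comes with its mirror image, the charge $\bar u$ at $\bar w$. We write $\E_\nu$ for the ensemble reweighted by $\prod_jg_\nu(e^{i\theta_j})$.

The symbol \eqref{symbol} equals $e^{V_0}g_\nu$, where $\nu$ consists of the charges $u_j$ at $e^{it_j}$, their mirror images in the Jacobi case, and the measure $-2\sum_{k\ge1}kV_{-k}w^{-k}\frac{dw}{2\pi iw}$ on a fixed circle of radius less than $1$. We may assume that $V_0=0$.

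The \emph{depth} of a point $w$ is $N(1-|w|)$, and the depth of a measure is the smallest depth in its support. The image of $\nu$ under $w\mapsto sw$ is denoted $s_*\nu$. Constants may depend on $\beta,a,b$, on bounds for the total variation and the number of point charges, and on a fixed lower bound $h>0$ for the depth. They never depend on $n$ or on the positions of the charges.

For $\nu$ of positive depth, let $\hat\nu=\nu+q_+\delta_1+q_-\delta_{-1}$ and
\begin{gather*}
\G(\nu)=-\frac\sigma{2\beta}\iint\log(1-z\bar w)\,d\nu(z)\ol{d\nu(w)}-\frac\sigma\beta\Re\int\big(q_+\log(1-z)+q_-\log(1+z)\big)d\nu(z),\\
M(z)=-\frac1\beta\int\frac{\bar w\,\ol{d\hat\nu(w)}}{1-z\bar w},\qquad\Delta(z)=\E_\nu W(z)-M(z),\qquad\R(\nu)=\log Z(\nu)-\G(\nu).
\end{gather*}
Expanding the logarithms shows that $\Z_n[g_\nu]=e^{\G(r_*\nu)}$. If the charges move with velocities $\dot w$, then
\begin{equation}\label{variation}
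\dot\G=-\sigma\Re\int\dot w\,M(w)\,d\nu(w),\qquad\dot\R=-\sigma\Re\int\dot w\,\Delta(w)\,d\nu(w).
\end{equation}
Since $|M(w)|\le C/(1-|w|)$, moving charges by $\mathcal O(1/N)$ at depth at least $h$ changes $\G$ by $\mathcal O(1)$.

Let $\xi$ be smooth and $2\pi$-periodic, and odd in the Jacobi case. The vector field $\sum_j\xi(\theta_j)\partial_j$ is tangent to the walls $\theta_j=\theta_k$, and also to $\theta_j=0,\pi$ in the Jacobi case. Changing variables along its flow gives, for smooth $F$,
\begin{equation}\label{ibp}
\E_\nu\Big[F\,\mathcal D\xi+\sum_j\xi(\theta_j)\partial_jF\Big]=0,
\end{equation}
where
\[
\frac{\mathcal D\xi}\sigma=\frac\beta4\sum_{p,p'}\big(\xi(\vartheta_p)-\xi(\vartheta_{p'})\big)\cot\frac{\vartheta_p-\vartheta_{p'}}2+\Big(1-\frac\beta2\Big)\sum_p\xi'(\vartheta_p)+\sum_p\xi(\vartheta_p)\,\partial_\vartheta\log g_{\hat\nu}(\zeta_p).
\]
The diagonal terms are defined by continuity, and the shift $-\beta/2$ in $q_\pm$ compensates for the terms with $\zeta_{p'}=\bar\zeta_p$. In the Jacobi case the right hand side vanishes for even $\xi$. We may therefore use any complex $\xi$, provided that we take its odd part in the second term of \eqref{ibp}.

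We choose $\xi(\theta)=1/(e^{i\theta}-z)$ with $|z|<1$. We have $\cot\frac{\vartheta-\vartheta'}2=i\frac{\zeta+\zeta'}{\zeta-\zeta'}$ and
\[
\partial_\vartheta\log g_{\hat\nu}(\zeta)=\frac i2\int\frac{w}{\zeta-w}\,d\hat\nu-\frac i2\int\frac{\bar w\zeta}{1-\bar w\zeta}\,\ol{d\hat\nu}.
\]
Partial fractions then give
\begin{multline}\label{loop}
\frac{2\,\mathcal D\xi}{i\sigma}=-\beta W(z)\big(N+zW(z)\big)+\beta NM(z)-(2-\beta)\big(zW(z)\big)'-\Big(q_+\frac{1+z}{1-z}+q_-\frac{1-z}{1+z}\Big)W(z)\\
+\int w\,\frac{W(z)-W(w)}{z-w}\,d\nu(w)-\int\bar w\,\frac{zW(z)+\ol{wW(w)}}{1-z\bar w}\,\ol{d\nu(w)}.
\end{multline}
The terms containing $W(\pm1)$ have cancelled, because $W(\pm1)$ is real in the Jacobi case.

\begin{lemma}\label{locallaw}
If $\nu$ and $z$ have depth at least $h$, then $\E_\nu|W(z)|^2\le C(1-|z|)^{-2}$.
\end{lemma}

\begin{proof}
Let $\eta=1-|z|$, $\Lambda=N+|W(z)|$ and $Y=W(z)(N+zW(z))$. We have
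\begin{equation}\label{ward}
\sum_p|\zeta_p-z|^{-2}=\frac{N+2\Re(zW(z))}{1-|z|^2}\le\frac{2\Lambda}\eta.
\end{equation}
In particular $\Re(N+zW)\ge N/2$. Together with $|W|\le2N$ for $|z|\le\frac12$, this gives $|Y|\ge c|W(z)|\Lambda$.

All terms in \eqref{loop} except the first are bounded by $C\eta^{-1}(\Lambda+\int|W|\,d|\nu|)$. For the derivative, and for the difference quotient when $|z-w|<\eta/2$, this follows from \eqref{ward}. For the other terms it is immediate. Now take $F=\bar Y$ in \eqref{ibp}. By \eqref{ward}, the second term there is at most $C\Lambda^2/\eta^2$. The Cauchy--Schwarz inequality yields
\[
\E_\nu|Y|^2\le C\eta^{-2}(N^2+\mathfrak m),\qquad\mathfrak m=\sup_{|w|\le1-h/N}\E_\nu|W(w)|^2<\infty.
\]
Since $|Y|\ge c|W|^2$, we get $\mathfrak m^2\le CN^2(N^2+\mathfrak m)$, and so $\mathfrak m\le CN^2$. The bound $|Y|\ge cN|W|$ now gives the claim.
\end{proof}

Write $\av W=\E_\nu W$. Let $\eta\ge h/N$ and $|z|\le1-\eta$. By Lemma \ref{locallaw} with $h/2$ in place of $h$, and by Cauchy's estimate, $|\av W'(z)|\le C\eta^{-2}$. The expectation of \eqref{loop} vanishes, and therefore
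\begin{equation}\label{mean}
\beta N\Delta(z)=\int w\,\frac{\av W(z)-\av W(w)}{z-w}\,d\nu(w)-\int\bar w\,\frac{z\av W(z)+\ol{w\av W(w)}}{1-z\bar w}\,\ol{d\nu(w)}+\mathcal O(\eta^{-2}).
\end{equation}
The charges in $|w|\le1-\eta$ contribute $\mathcal O(\eta^{-2})$ to these integrals.

\begin{proposition}\label{smooth}
If $\nu$ has depth at least $h$, then $|\R(\nu)|\le C$.
\end{proposition}

\begin{proof}
For $0\le s\le1$, the measure $s_*\nu$ is supported in $|w|\le1-\eta$, where $\eta=1-s(1-h/N)$. By \eqref{variation} and \eqref{mean}, $|\frac d{ds}\R(s_*\nu)|\le C/(N\eta^2)$. This integrates to $C/h$, and $\R$ vanishes at $s=0$.
\end{proof}

\subsection{Screening}
A \emph{cluster} with centre $\omega$ on the unit circle and \emph{shape} $(x_j,u_j)_j$ is a measure $\sum_ju_j\delta_{\omega e^{ix_j/N}}$ with $x_j\in\mathbb H$. In the Jacobi case, each cluster is either symmetric and centred at $\pm1$ (an \emph{edge cluster}), or accompanied by its mirror image. With $U=\sum u_j$ and $P=\sum u_jx_j$, the \emph{screening charge} of the cluster is
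\[
\lambda^R=-\Big(2U+\frac{iP}R\Big)\delta_{\omega e^{-R/N}}+\Big(U+\frac{iP}R\Big)\delta_{\omega e^{-2R/N}}.
\]
Adding it produces a cluster with $\sum u_j=\sum u_jx_j=0$, and respects the symmetry.

\begin{proposition}\label{screen}
Consider a bounded number of clusters $\nu_c$ with bounded shapes and $\Im x_j\ge h$, and a measure $\lambda$ of bounded total variation and depth at least $R$, where $R_0\le R\le N$. One can move the centres, keeping the shapes and the symmetry, so that the distances between centres change by factors $e^{\mathcal O(1/R)}$, and so that the moved clusters $\tilde\nu_c$ and their screening charges satisfy
\[
\R\Big(\lambda+\sum_c\nu_c\Big)=\R\Big(\sum_c(\tilde\nu_c+\tilde\lambda_c^R)\Big)+\mathcal O(1/R).
\]
Here $R_0$ and the implied constants depend only on $\beta,a,b,h$ and the stated bounds.
\end{proposition}

\begin{proof}
We use paths of the form $\nu=s_*\mu+\sum_c\nu_c$, $0\le s\le1$, in which the centres $\omega_c$ depend on $s$. Here $\mu$ is either $\lambda$, or the sum of the screening charges attached to the current centres. The measure $s_*\mu$ is supported in $|w|\le1-\eta$, where $\eta=1-s(1-R/2N)$, and $\int_0^1ds/(N\eta^2)=2/R$.

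Let $|z|\le1-\eta$, and let $w$ be a point of $\nu_c$. If $R_0$ is large, both $\frac1{w-z}$ and $\frac{\bar w}{1-z\bar w}$ equal $\frac1{\omega_c-z}+\mathcal O(\frac1{N\eta^2})$. Since $\av W(w)=\mathcal O(N)$ and $\av W(z)=\mathcal O(1/\eta)$, equation \eqref{mean} becomes
\begin{equation}\label{force}
\beta N\Delta(z)=2i\sum_c\frac1{\omega_c-z}\Im\int w\av W(w)\,d\nu_c(w)+\mathcal O(\eta^{-2}).
\end{equation}
We claim that $\av W$ can be replaced by $\Delta$ here. To see this, we estimate the three contributions to $M=\av W-\Delta$.
\begin{itemize}
\item The part of $M$ due to $s_*\mu$ is $\mathcal O(1/\eta)$, and so contributes $\mathcal O(\eta^{-2})$.
\item The part due to the clusters contributes a constant times $\sum_{c,c'}I_{cc'}/(\omega_c-z)$, where
\[
I_{cc'}=\Im\iint\frac{w\bar w'}{1-w\bar w'}\,d\nu_c(w)\ol{d\nu_{c'}(w')}=-I_{c'c}.
\]
As $|1-w\bar w'|\ge\max(h/2N,|\omega_c-\omega_{c'}|-C/N)$, we have $|I_{cc'}|\le C/|\omega_c-\omega_{c'}|$. Pairing $(c,c')$ with $(c',c)$ gives $\mathcal O(\eta^{-2})$.
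\item The part due to $q_\pm\delta_{\pm1}$ involves $\Im\int\frac{w}{1\mp w}\,d\nu_c$. This vanishes for edge clusters, changes sign under mirroring, and is $\mathcal O(1/|\omega_c\mp1|)$. Since $|\omega_c-\bar\omega_c|\le2|\omega_c\mp1|$, pairing each cluster with its mirror image gives $\mathcal O(\eta^{-2})$.
\end{itemize}
Hence
\begin{equation}\label{force2}
\Delta(z)=\frac{2i}{\beta N}\sum_c\frac{F_c}{\omega_c-z}+\mathcal O\Big(\frac1{N\eta^2}\Big),\qquad F_c=\Im\int w\Delta(w)\,d\nu_c(w).
\end{equation}

We have no useful bound on $F_c$, so we choose the motion of the centres to cancel it. Let them solve
\[
\frac{d}{ds}\arg\omega_c=v_s(\omega_c),\qquad v_s(\omega)=-\frac2{\beta N}\Im\int\frac{w\,d\mu(w)}{\omega-sw}.
\]
This is a smooth system of ordinary differential equations on a torus. In the Jacobi case $v_s(\bar\omega)=-v_s(\omega)$, so that the symmetry is preserved and edge clusters stay fixed. We have $|v_s|\le C/(N\eta)$, and $v_s$ has Lipschitz constant at most $C/(N\eta^2)$. Distances between centres therefore change by factors $e^{\mathcal O(1/R)}$.

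Now apply \eqref{variation}. The rotation of the clusters contributes $\sigma\sum_cv_s(\omega_c)F_c$ to $\frac{d}{ds}\R$. By \eqref{force2}, the dilation of $\mu$ contributes $-\sigma\sum_cv_s(\omega_c)F_c+\mathcal O(1/(N\eta^2))$. If $\mu$ is attached to the centres, its rotation contributes $\mathcal O(1/(N\eta^2))$, because $\Delta=\mathcal O(1/\eta)$ on the support of $s_*\mu$. Thus $\R$ changes by $\mathcal O(1/R)$ along the path.

We first take $\mu=\lambda$ and go from $s=1$ to $s=0$. This removes $\lambda$, since charges at the origin have no effect. We then take for $\mu$ the screening charges and go from $s=0$ to $s=1$.
\end{proof}

\section{Bounds for charges on the circle}\label{s:bounds}

In this section $\nu=\lambda+\sum_ju_j\delta_{w_j}$, where $\lambda$ has depth at least $\frac12$, $|w_j|\le1$, and the finite sum includes the mirror images. Let
\[
\Xi(\zeta)=\prod_j\min(1,N|\zeta-w_j|)^{-\max(0,-\Re u_j)},
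\]
and let $\varpi_N$ be obtained from $\varpi$ by replacing $e^{i\theta}$ by $re^{i\theta}$. We will use the condition
\begin{equation}\label{int}
N\int_J\Xi(e^{i\theta})\,\frac{\varpi(\theta)}{\varpi_N(\theta)}\,d\theta\le C\qquad\text{for every interval $J$ of length $1/N$.}
\end{equation}

By H\"older's inequality, \eqref{int} holds for arbitrary positions if $\sum|u_j|$ is small enough. It also holds for large $n$ if the point charges form clusters with bounded shapes, at mutual distances much larger than $1/N$, whose charges lie in compact sets of admissible vectors. For an edge cluster, we count each mirror pair once and require $a$-admissibility at $1$ and $b$-admissibility at $-1$.

Indeed, each $J$ is affected by at most one cluster. After rescaling by $N$, H\"older's inequality reduces \eqref{int} to the boundedness of $\int_{-C}^C|v-v_0|^{-\|u\|_-}dv$ in the bulk. At the edge $1$, the substitution $y=v^2$ reduces it to the boundedness of $\int_0^Cy^a|y-y_0|^{-\|u\|_-}dy$ for $y_0\ge0$, and similarly at $-1$. Since admissibility is an open condition, \eqref{int} then also holds for the charges $pu_j$, for some $p>1$.

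The next proof compares two symbols one particle at a time, by means of a local version of the weighted polynomial inequalities in \cite{MT}. We repeatedly use
\begin{equation}\label{elem}
|1-sy|^2\ge s|1-y|^2\qquad(|y|\le1,\ 0\le s\le1).
\end{equation}

\begin{proposition}\label{upper}
If \eqref{int} holds, then $Z(\nu)\le Ce^{\G(r_*\nu)}$.
\end{proposition}

\begin{proof}
Let $\nu'=\lambda+\sum_ju_j(2\delta_{rw_j}-\delta_{r^2w_j})$ and $\chi_j(\zeta)=(1-r)^2/|\zeta-rw_j|^2$. With $y=w_j\bar\zeta$, we have $g_\nu/g_{\nu'}=\prod_j|\Theta_j^{u_j}|$, where
\[
\Theta_j=\frac{(1-y)(1-r^2y)}{(1-ry)^2}=1-\frac{(1-r)^2y}{(1-ry)^2},\qquad|\arg\Theta_j|\le\pi.
\]
Thus $|\Theta_j-1|\le\chi_j$, and $|\Theta_j|$ is comparable to $\min(1,N|\zeta-w_j|)$. Distinguishing whether or not all $\chi_j$ are at most $\frac12$, we find
\begin{equation}\label{pointwise}
g_\nu\le g_{\nu'}\Big(1+C\,\Xi\sum_j\chi_j\Big).
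\end{equation}

If all particles but one are fixed, the interaction of the remaining particle $\zeta=e^{i\theta}$ with them is proportional to $|T(\zeta)|^\beta$. Here $T$ is a polynomial of degree at most $N$ with all its zeros on the circle. In the Jacobi case we may integrate over the whole circle, by symmetry. Let $H$ be the function on the closed disk which equals $|T|^\beta\varpi g_{\nu'}$ on the circle and whose logarithm is the Poisson integral of its boundary values. By \eqref{elem}, $|T(\zeta)|\le r^{-N/2}|T(r\zeta)|$. Since $\nu'$ has depth at least $\frac12$, it follows that
\[
H(\zeta)\le C\,\frac{\varpi}{\varpi_N}\,H(r\zeta)\le C\,\frac{\varpi}{\varpi_N}\int\mathsf P(\zeta,\zeta')H(\zeta')\,d\theta',
\]
where $\mathsf P$ is the Poisson kernel at radius $r$, and the second step is Jensen's inequality.

The function $\mathsf P(\cdot,\zeta')\chi_j$ varies by a bounded factor on arcs of length $1/N$. Moreover, $\chi_j$ is itself a multiple of a Poisson kernel. By \eqref{int} and the semigroup property,
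\[
\int\mathsf P(\zeta,\zeta')\chi_j(\zeta)\,\Xi(\zeta)\frac{\varpi}{\varpi_N}\,d\theta\le C\int\mathsf P(\zeta,\zeta')\chi_j(\zeta)\,d\theta\le C\chi_j(\zeta').
\]
Together with \eqref{pointwise}, this gives, for some $K\ge1$ independent of $T$,
\[
\int|T|^\beta\varpi\,g_\nu\,d\theta\le\int|T|^\beta\varpi\,g_{\nu'}\prod_j(1+\chi_j)^K\,d\theta.
\]
A direct computation shows that $1+\chi_j\le r^{-1}|1-r^2y|^2/|1-ry|^2$. Hence $g_{\nu'}\prod_j(1+\chi_j)^K\le e^{C/N}g_{\nu''}$, where $\nu''=\nu'+2K\sum_j(\delta_{r^2w_j}-\delta_{rw_j})$. Replacing the symbol for one particle at a time, we obtain $Z(\nu)\le CZ(\nu'')$.

Finally, $Z(\nu'')\le Ce^{\G(\nu'')}$ by Proposition \ref{smooth}. The measure $\nu''$ arises from $r_*\nu$ by moving a bounded amount of charge by $\mathcal O(1/N)$ at depth at least $\frac12$, so $\G(\nu'')=\G(r_*\nu)+\mathcal O(1)$.
\end{proof}

\begin{lemma}\label{wegner}
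There is $\epsilon>0$ such that, for $\mu$ of depth at least $\frac12$, $|w|\le1$ and $0<\delta<1$,
\[
\mathbb P_\mu\Big(\min_p|\zeta_p-w|<\frac\delta N\Big)\le C\delta^\epsilon,\qquad\E_\mu\sum_p|\zeta_p-rw|^{-2}\le CN^2.
\]
In particular, the expected number of points in an arc of length $1/N$ is bounded.
\end{lemma}

\begin{proof}
The second bound follows from \eqref{ward} and Lemma \ref{locallaw}. On the event in the first bound, \eqref{elem} gives $|e^{L(w)-L(rw)}|\le C\delta$. On the other hand, $\E_\mu|e^{L(w)-L(rw)}|^{-\epsilon}\le C$ for small $\epsilon$, by Propositions \ref{smooth} and \ref{upper}. Markov's inequality concludes the proof.
\end{proof}

\begin{proposition}\label{continuity}
Suppose that \eqref{int} holds for the charges $pu_j$, for some $p>1$, and let $\nu^h=(e^{-h/N})_*\nu$. Then $Z(\nu^h)/Z(\nu)\to1$ as $h\to0$, uniformly in $n$ and $\nu$.
\end{proposition}

\begin{proof}
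For $0\le h\le1$, let $X_h=\sigma\Re\int L\,d(\nu^h-\nu^1)$, so that $Z(\nu^h)=Z(\nu^1)\,\E_{\nu^1}e^{X_h}$. For real $s$,
\[
\E_{\nu^1}e^{sX_h}=Z\big(s\nu^h+(1-s)\nu^1\big)/Z(\nu^1).
\]
By Propositions \ref{smooth} and \ref{upper}, this is bounded for $s=p$ and for small negative $s$; note that by \eqref{elem}, condition \eqref{int} passes from $\nu$ to $\nu^h$. Hence the variables $e^{X_h}$ are uniformly integrable, and $\E_{\nu^1}e^{X_0}\ge c$ by Jensen's inequality. It remains to show that $X_h-X_0\to0$ in probability, uniformly.

Let $\delta<\frac12$, and let $\Omega$ be the event that no $\zeta_p$ is within $\delta/N$ of any $w_j$. Its complement has probability $\mathcal O(\delta^\epsilon)$. On $\Omega$, for $w$ in the support of $\nu$ and $r\le s\le1$, we have $|\zeta_p-sw|\ge c\delta|\zeta_p-rw|$. Therefore
\[
|W(sw)|\le|W(rw)|+\frac C{N\delta}\sum_p|\zeta_p-rw|^{-2}.
\]
Lemmas \ref{locallaw} and \ref{wegner} now give $\E_{\nu^1}[|X_h-X_0|\,1_\Omega]\le Ch/\delta$. We let $h\to0$ and then $\delta\to0$.
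\end{proof}

\section{Local eigenvalue statistics}\label{s:local}

The individual limits below are the Sine$_\beta$ and hard edge processes \cite{KS,RR,HM}. What we need in addition is their independence, at distances which may be only slightly larger than $1/N$.

\begin{proposition}\label{local}
Let $\tau_c$ be finitely many angles depending on $n$, whose mutual distances on the circle are much larger than $1/N$. In the Jacobi case, assume also that $\tau_c\in(0,\pi)$ and $N\min(\tau_c,\pi-\tau_c)\to\infty$. Then the point processes $\{N(\theta_j-\tau_c)\}$, and in the Jacobi case also $\{N\theta_j\}$ and $\{N(\pi-\theta_j)\}$, converge jointly in law to independent point processes. The limit at $\tau_c$ depends only on $\beta$, and is the same in both ensembles. The limits at the edges depend only on $(\beta,a)$ and $(\beta,b)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Pr\"ufer phases.}
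Killip and Nenciu \cite[Theorems 1, 2 and Sections 4, 5]{KN} construct a random probability measure $\sum_p\mu_p\delta_{\zeta_p}$ with independent Verblunsky coefficients $\alpha_0,\dots,\alpha_{N-1}$. Its weights are independent of the points and have mean $1/N$. Put $\gamma_k=\alpha_{N-2-k}$.

In the circular case, $\alpha_{N-1}$ is uniform on the circle, and $\gamma_k$ has density proportional to $(1-|\gamma|^2)^{\beta(k+1)/2-1}$ in the disk. In the Jacobi case, $\alpha_{N-1}=-1$, and $\gamma_k$ has density proportional to $(1-\gamma)^{s-1}(1+\gamma)^{s'-1}$ on $(-1,1)$, where
\[
(s,s')=\big(\tfrac{k\beta}4+a+1,\tfrac{k\beta}4+b+1\big)\ \text{ for even }k,\qquad(s,s')=\big(\tfrac{(k-1)\beta}4+a+b+2,\tfrac{(k+1)\beta}4\big)\ \text{ for odd }k.
\]
These laws do not depend on $N$. In both cases, $\E|\gamma_k|^2=\frac2{\beta k}+\mathcal O(k^{-2})$ and $\E|\gamma_k|^4=\mathcal O(k^{-2})$. In the circular case $\E\gamma_k=\E\gamma_k^2=0$, and in the Jacobi case
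\[
\E\gamma_k=-\frac{q_++1-(-1)^k(q_-+1)}{\beta k}+\mathcal O(k^{-2}).
\]

Define $\psi_0(t)=t+\arg\alpha_{N-1}$ and
\[
\psi_{k+1}(t)=\psi_k(t)+t+2\Im\log\big(1+\gamma_ke^{-i\psi_k(t)}\big).
\]
This is the Schur algorithm read backwards: $e^{i\psi_{N-1}(t)}=zf(z)$ for $z=e^{it}$, where $f$ is the Schur function of the measure. Consequently
\begin{equation}\label{cot}
\cot\frac{\psi_{N-1}(t)}2=\sum_p\mu_p\cot\frac{t-\vartheta_p}2.
\end{equation}
The function $\psi_{N-1}$ is increasing, and the $\vartheta_p$ are the points where it lies in $2\pi\mathbb Z$.

Differentiating \eqref{cot} gives $\psi_{N-1}'(t)\le4\sum_p\mu_p|\zeta_p-e^{it}|^{-2}$. Suppose that no $\zeta_p$ is within $\delta/N$ of $e^{i\tau}$. Then for $|t-\tau|\le\delta/2N$, this bound is at most $C\delta^{-2}\sum_p\mu_p|\zeta_p-re^{i\tau}|^{-2}$. We apply Lemma \ref{wegner} to the ensemble with $N$ replaced by $\ell+1$, where $\ell$ is odd. It shows that for any $\tau$,
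\begin{equation}\label{entrance}
\psi_\ell'(t)\le\Lambda\ell\quad\text{for all }|t-\tau|\le1/(\Lambda\ell),
\end{equation}
with probability tending to $1$ as $\Lambda\to\infty$, uniformly in $\ell$ and $\tau$.

\medskip\noindent\textbf{Step 2: diffusion limit.}
Fix finitely many real values of $x$, including $0$. Put $\varphi_k^c(x)=\psi_k(\tau_c+x/N)-k\tau_c$ and $\gamma_k^c=\gamma_ke^{-ik\tau_c}$. In the Jacobi case we add two indices $c=\pm$, with
\[
\varphi_k^+(x)=\psi_k(\tfrac xN)-\pi,\quad\gamma_k^+=-\gamma_k,\qquad\varphi_k^-(x)=\psi_k(\pi+\tfrac xN)-(k+2)\pi,\quad\gamma_k^-=(-1)^k\gamma_k.
\]
Note that $\varphi_k^\pm(0)=0$. In all cases,
\begin{equation}\label{recursion}
\varphi^c_{k+1}-\varphi^c_k=\frac xN+2\Im\big(\gamma_k^ce^{-i\varphi_k^c}\big)-\Im\big((\gamma_k^c)^2e^{-2i\varphi_k^c}\big)+\mathcal O(|\gamma_k|^3).
\end{equation}
Fix $\varepsilon>0$, let $\ell=\varepsilon N+\mathcal O(1)$ be odd, and condition on $\psi_\ell$. For $\varepsilon\le s\le1$, consider
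\[
X_s^c=\sum_{\ell\le k<sN}\gamma_k^c,\qquad Y_s^c=\sum_{\ell\le k<sN}(\gamma_k^c)^2.
\]
By partial summation, $\sum_{\ell\le k<sN}e^{iky}/k\to0$ uniformly in $s$ if $N\operatorname{dist}(y,2\pi\mathbb Z)\to\infty$. Hence all oscillating contributions to the means and covariances vanish. By the functional central limit theorem for independent summands, the processes $X^c$ converge to independent limits.

In the bulk, the limits satisfy $dX^c=(\beta s)^{-1/2}dB^c$ and $Y^c=0$, where $B^c$ has standard Brownian real and imaginary parts. At the edges, with real Brownian motions $B^\pm$,
\[
dX^\pm=\frac{q_\pm+1}{\beta s}\,ds+\sqrt{\frac2{\beta s}}\,dB^\pm,\qquad dY^\pm=\frac{2\,ds}{\beta s}.
\]
The error terms in \eqref{recursion} have a sum which tends to $0$ in $L^1$. Each of $X^c,Y^c$ is the sum of a martingale with bounded second moment and a process with bounded variation. For such driving processes and bounded Lipschitz coefficients, convergence in law of the drivers implies that of the solutions \cite[Theorem 5.4]{KP}. Thus, uniformly for initial values in compact sets modulo $2\pi$, the phases converge to the solutions on $[\varepsilon,1]$ of
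\begin{align}
d\varphi&=x\,ds+\frac2{\sqrt{\beta s}}\Im\big(e^{-i\varphi}dB^c\big)&&\text{in the bulk},\label{bulk}\\
d\varphi&=x\,ds-2\sin\varphi\circ dX^\pm&&\text{at the edges},\label{edge}
\end{align}
where $\circ$ denotes the Stratonovich integral. Given the initial values, different indices $c$ give independent solutions. By \eqref{entrance}, for small $\varepsilon$ and with a probability close to $1$, the initial values satisfy
\begin{equation}\label{initial}
|\varphi_\varepsilon(x)-\varphi_\varepsilon(0)|\le\Lambda\varepsilon|x|.
\end{equation}
We now show that the laws at time $1$ have limits as $\varepsilon\to0$, uniformly under \eqref{initial}.

\medskip\noindent\textbf{Step 3: the bulk.}
Let $d\tilde B=e^{-i\varphi(0)}dB^c$. The difference $\delta=\varphi(x)-\varphi(0)$ solves
\[
d\delta=x\,ds+\frac2{\sqrt{\beta s}}\Im\big((e^{-i\delta}-1)\,d\tilde B\big).
\]
The difference of two solutions is a martingale of constant sign, so its $L^1$ norm is constant. The solution $\delta^{\varepsilon}$ started from $0$ at time $\varepsilon$ has the sign of $x$ and mean $x(s-\varepsilon)$. For $\varepsilon<\varepsilon'$ we therefore have
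\[
\E|\delta_1-\delta_1^{\varepsilon'}|\le(\Lambda\varepsilon+\varepsilon')|x|.
\]
In particular, $\delta^{\varepsilon'}_1$ converges as $\varepsilon'\to0$, and $\delta_1$ has the same limit. The increment of $\varphi(0)$ over $[\varepsilon,\varepsilon']$ is Gaussian with variance $\frac4\beta\log(\varepsilon'/\varepsilon)$, and is independent of $\delta^{\varepsilon'}$ and of the later increments. Letting $\varepsilon\to0$ and then $\varepsilon'\to0$, we see that $\varphi_1(0)$ modulo $2\pi$ becomes uniform and independent of the differences.

\medskip\noindent\textbf{Step 4: the edges.}
We consider $c=+$, the other edge being identical with $b$ in place of $a$. Extend the increments of $X^+$ to $(0,1]$, and let $\cE_s=e^{2(X_1^+-X_s^+)}$. Almost surely, $\cE_s=s^{\kappa+o(1)}$ as $s\to0$, where $\kappa=1-4(a+1)/\beta<1$. The solution of \eqref{edge} is $\varphi=2\arg(y_1+i\cE y_2)$, where
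\[
y_1'=-\tfrac x2\,\cE y_2,\qquad y_2'=\tfrac x2\,\cE^{-1}y_1,\qquad y_1(\varepsilon)=1,\qquad y_2(\varepsilon)=\frac{\tan(\varphi_\varepsilon/2)}{\cE_\varepsilon}=\mathcal O\Big(\frac\varepsilon{\cE_\varepsilon}\Big).
\]
Hence
\[
y_1(s)=1-\frac x2\,y_2(\varepsilon)\int_\varepsilon^s\cE-\frac{x^2}4\int_\varepsilon^s\cE_v^{-1}\Big(\int_v^s\cE\Big)y_1(v)\,dv.
\]
Since $\kappa<1$, the functions $\cE_v^{-1}$ and $\cE_v^{-1}\int_v^1\cE$ are integrable at $0$, and both $y_2(\varepsilon)$ and $y_2(\varepsilon)\int_\varepsilon^1\cE$ tend to $0$. By Gronwall's lemma, $(y_1,y_2)$ converges uniformly to the solution with $\varepsilon=0$ and initial value $(1,0)$. This solution never vanishes, so $\varphi_1$ converges. The limit of $y_1(1)$ is an entire function of $x$ which equals $1$ at $x=0$. For all but countably many $x$, the limit of $\varphi_1(x)$ is thus almost surely not in $\pi+2\pi\mathbb Z$.

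\medskip
The number of eigenangles in an interval is a difference of two values of $\lfloor\psi_{N-1}/2\pi\rfloor$. Steps 2--4 therefore give the joint convergence of these numbers, with independence between different $c$, for intervals with endpoints outside a countable set. This implies the proposition.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{constant}}\label{s:proofs}

\subsection{Separated clusters}

\begin{proposition}\label{clusters}
Along a sequence $n\to\infty$, let $\nu=\lambda+\sum_c\nu_c$, where $\lambda$ has bounded total variation and depth tending to infinity. Suppose that the shapes of the clusters $\nu_c$ converge to admissible shapes, in the sense of Section \ref{s:bounds}, and that $N|\omega_c-\omega_{c'}|\to\infty$ for $c\ne c'$. Then
\[
\log Z(\nu)-\G(r_*\nu)\to\sum_c\Psi_c,
\]
where each mirror pair of clusters is counted once. For a cluster in the bulk, $\Psi_c$ depends only on the limiting shape and on $\beta$, and is the same in both ensembles. For an edge cluster at $1$ or $-1$, it depends in addition only on $a$ or $b$, respectively.
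\end{proposition}

\begin{proof}
Suppose first that $\Im x_j\ge h>0$ for all shapes. Fix a large $R$, and let $\tilde\nu$ be the screened measure from Proposition \ref{screen}. Its centres $e^{i\tau_c}$ are still separated. With $v=N(\theta-\tau_c)\in(-\pi N,\pi N]$, a screened cluster contributes to $\log g_{\tilde\nu}(e^{i\theta})$ the function
\[
\Phi_N^c(v)=\Re\sum_ju_j\log\big(1-e^{i(x_j-v)/N}\big),
\]
where the sum includes the screening charges. Since $\sum u_j=\sum u_jx_j=0$, Taylor's formula in $x$ gives $|\Phi_N^c(v)|\le C_R/(1+v^2)$. Moreover, $\Phi_N^c(v)\to\Re\sum_ju_j\log(i(v-x_j))$ locally uniformly.

By Proposition \ref{local}, and by Lemma \ref{wegner} for the tails, $\sum_j\log g_{\tilde\nu}(e^{i\theta_j})$ converges in law to a sum of independent random variables, one for each cluster or mirror pair.

In $\G(\tilde\nu)$, the interaction of a screened cluster with any other cluster, or with a charge $q_\pm\delta_{\pm1}$ away from its centre, tends to zero because the cluster is neutral. For the same reason, the remaining terms converge. A mirror pair has total weight $2\sigma=1$, as does one cluster in the circular case. The same reasoning shows that $\G(2\tilde\nu)$ is bounded, so $Z(2\tilde\nu)$ is bounded by Proposition \ref{smooth}. This gives uniform integrability, and we conclude that $\R(\tilde\nu)\to\sum_c\rho_c^R$, where $\rho_c^R$ depends only on $R$ and on the data listed in the statement. Hence
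\[
\limsup_{n\to\infty}\Big|\R(\nu)-\sum_c\rho_c^R\Big|\le C/R.
\]
Applied to a single cluster, this gives $|\rho_c^R-\rho_c^{R'}|\le C/R+C/R'$. Thus $\rho_c^R$ has a limit $\rho_c$ as $R\to\infty$, and $\R(\nu)\to\sum_c\rho_c$.

In the general case we write, for $0<h\le1$,
\[
\log Z(\nu)-\G(r_*\nu)=\log\frac{Z(\nu)}{Z(\nu^h)}+\R(\nu^h)+\big(\G(\nu^h)-\G(\nu^1)\big).
\]
We have just shown that the second term converges to a sum over the clusters. So does the third, since
\[
\log(1-e^{-2h/N}z\bar w)-\log(1-e^{-2/N}z\bar w)
\]
tends to zero if $N|1-z\bar w|\to\infty$ and converges if $z,w$ belong to the same cluster, and similarly for the linear terms of $\G$. By Proposition \ref{continuity}, the first term tends to zero as $h\to0$, uniformly in $n$. As before, the case of a single cluster shows that its contribution converges as $h\to0$, and the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
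Define $\T(x;u)=e^{\Psi}$ for the bulk cluster of shape $(x_j,u_j)_j$. Define $\T_a(x;u)=e^\Psi$ for the edge cluster at $1$ which consists of the charges $(x_j,u_j)$ and $(-\bar x_j,\bar u_j)$. These functions are continuous, because Proposition \ref{clusters} allows convergent shapes. The reflection $\theta\mapsto\pi-\theta$ exchanges $a$ and $b$, maps $(t_j,u_j)$ to $(\pi-\bar t_j,\bar u_j)$, and preserves $\Z_n$. It shows that a cluster at $-1$ contributes the factor $\T_b$ in \eqref{mainformula}.

It suffices to prove \eqref{mainformula} along a subsequence of any given sequence of data with $n,nd\to\infty$. We may assume that the partition is fixed and that $u$ converges. We may also assume that each of $N(t_j-t_k)$, $Nt_j$, $N(\pi-t_j)$ and $N\Im t_j$ either converges or tends to infinity in modulus.

Put the charges with $N\Im t_j\to\infty$, and those representing $V$, into $\lambda$. The other charges form separated clusters. Since $nd\to\infty$, each cluster lies in one block, and the edge clusters lie in $I_\pm$. All clusters are therefore admissible, and Proposition \ref{clusters} gives
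\begin{equation}\label{limit}
\log\big(\E_n[g]/\Z_n[g]\big)\to\sum_c\Psi_c.
\end{equation}

Now let $I$ be one of the blocks $I_1,\dots,I_p$. For each $n$, choose $N'\ge n(1+N\max_j|t_j|)$ so large that $\log\T(Nt_I;u_I)$ is within $1/n$ of $\log Z(\nu')-\G((e^{-1/N'})_*\nu')$. Here $\nu'=\sum_{j\in I}u_j\delta_{e^{iNt_j/N'}}$, in the circular ensemble of size $N'$. Along this new sequence, the clusters have the same shapes as those in $I$, and they are separated. A second application of Proposition \ref{clusters} gives
\[
\log\T(Nt_I;u_I)\to\sum_{c\subset I}\Psi_c.
\]
The same argument in the Jacobi ensemble applies to $I_\pm$. Comparing with \eqref{limit} proves \eqref{mainformula}.

This argument also shows that any sequence of arguments $(x;u)$, with $u$ in a compact set, has a subsequence along which $\log\T$ or $\log\T_a$ has a finite limit. These logarithms are thus bounded. \qed

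\subsection{Proof of Theorem \ref{constant}}
The last argument, applied to a single cluster which moves away from the edge, shows that $\T_a(x+y;u)\to\T(x;u)$. For one singularity in the circular ensemble with $V=0$, the average $\E_n[g]$ is the product in the definition of $C_\beta(u)$, by Morris' integral \cite[Chapter 4]{F}. Since $\Z_n[g]\sim(n/2)^{|u|^2/2\beta}$, this gives the value of $\T$.

To prove \eqref{Ta}, we compare with the ensemble in which all charges are merged, as is done in \cite{AN} for the circular case. Let $g$ be the symbol \eqref{symbol} with $V=0$ and $t_j=x_j/N$. Let $g_0=(2-2\cos\theta)^A$ be the symbol with all $t_j=0$. For $0\le\Re t\le\pi$ and $\Im t\ge0$,
\[
\log(1-e^{i(t-\theta)})+\log(1-e^{i(t+\theta)})=it+\log(2\cos t-2\cos\theta),
\]
where the last argument is in $[-\pi,0]$. Therefore
\begin{equation}\label{ratio}
\frac{\E_n[g]}{\E_n[g_0]}=e^{-\frac12\Im\sum u_jx_j}\,\E^{(a+A,b)}\prod_{k=1}^n\phi_N(N\theta_k),\qquad\phi_N(v)=\prod_j\bigg|\Big(1-\frac{\sin^2\frac{x_j}{2N}}{\sin^2\frac v{2N}}\Big)^{u_j}\bigg|,
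\end{equation}
where the superscript indicates the parameters of the ensemble.

We have $\log\phi_N\to\log\phi$ locally uniformly away from $0$ and the real $x_j$, and $|\log\phi_N(v)|\le C/v^2$ for $C\le v\le\pi N$. By Proposition \ref{local} and Lemma \ref{wegner}, the product in \eqref{ratio} converges in law to the absolutely convergent product $\prod_k\phi(v_k)$.

For $p>1$ close to $1$, put $a'=a+A-pA$. Then $pu$ is $a'$-admissible. The $p$-th moment of the product in \eqref{ratio} is a constant times $\E_n^{(a',b)}[g^p]/\E_n^{(a',b)}[g_0^p]$, which is bounded by Theorem \ref{main} and \eqref{Zexplicit}. Hence the expectation in \eqref{ratio} converges to $\E\prod_k\phi(v_k)$.

Finally, $\E_n[g_0]=S_n(A)$, and \eqref{Zexplicit} gives
\[
\Z_n[g_0]\sim2^{-A(A+q_-)/\beta}N^{A(A+q_+)/\beta},\qquad\frac{\Z_n[g_0]}{\Z_n[g]}\to e^{Q(x;u)+\frac12\Im\sum u_jx_j}.
\]
Since $\E_n[g]/\Z_n[g]\to\T_a(x;u)$, this proves \eqref{Ta}. It also shows that the limit $D_\beta(a,A)$ exists and does not depend on $b$.

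For $\beta=2$, we have $\int_0^\infty|\phi(v)-1|\,\mathsf K_{a+A}(v,v)\,dv<\infty$. Indeed, $\phi-1=\mathcal O(v^{-2})$ at infinity, and admissibility gives integrability at $0$ and at the $x_j$. The operator $|\phi-1|^{1/2}\mathsf K_{a+A}|\phi-1|^{1/2}$ is thus of trace class, and the expectation of the multiplicative functional is given by the Fredholm series. \qed

\section{Moments of moments}\label{s:mom}

We now prove Corollary \ref{mom}. By Fubini's theorem, $\mathrm{MoM}_n=\pi^{-m}\int_{[0,\pi]^m}\E_n[g]\,dt$, where $V=0$ and all $u_j$ equal $u$. By Corollary \ref{groups}, the integrand is uniformly comparable to \eqref{Zexplicit}. We first locate the main contribution to the integral.

Order the points as $0=t_0\le t_1\le\dots\le t_m\le t_{m+1}=\pi$. Let $s_i$ be $-\log(m(t_{i+1}-t_i))$, truncated to $[0,\log n]$. For a longest gap, $s_i=0$. At a time $s\in(0,\log n)$, we join $t_i$ and $t_{i+1}$ if $s_i>s$. This divides $t_1,\dots,t_m$ into $k_+$ points joined to $0$, $k_-$ points joined to $\pi$, and bulk groups of sizes $k_1,k_2,\dots$. Let
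\[
e(s)=e_+(k_+)+e_-(k_-)+\sum_le_0(k_l).
\]
Up to $\mathcal O(1)$, the quantity $-\log|1-r^2z_j\bar z_k|$ is the time during which $t_j$ and $t_k$ are joined. Likewise, $-\log|1-r^2z_jz_k|$ is the time during which both are joined to the same edge, and $-\log|1\mp rz_j|$ is the time during which $t_j$ is joined to the corresponding edge. An edge group of size $k$ contains $k$ joined gaps, and a bulk group contains $k-1$. Hence
\[
\log\Z_n[g]=\int_0^{\log n}e(s)\,ds+\sum_is_i+\mathcal O(1).
\]
We use the $m$ gaps other than a longest one as coordinates. In terms of the corresponding $s_i$, Lebesgue measure is bounded by $Ce^{-\sum s_i}\prod_i(\delta_0+ds_i+\delta_{\log n})$.

Let $e_*=e_+(m)$ in case (a), and $e_*=e_0(m)$ in case (b). The ratios $e_\pm(k)/k$ are strictly increasing in $k$, and $e_0(k)/k$ is strictly convex with $e_0(1)=\varrho$. It follows that there is $\delta>0$ such that $e(s)\le e_*-\delta$, unless all $m$ points form a single group of the dominant type, in which case $e(s)=e_*$. The dominant type is a group at $0$ in case (a), or at either edge if $a=b$. In case (b), it is a bulk group.

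Let $T$ be the total time spent in other states. Then each $s_i$ is within $T$ of $0$ or of $\log n$. The configurations with $l\le T<l+1$ therefore contribute at most $Cn^{e_*}e^{-\delta l}(l+2)^m$, which is summable in $l$.

It remains to consider the configurations with $T$ bounded. In case (a), all points are then within $\mathcal O(1/n)$ of a dominant edge. For $t_j=x_j/N$, Theorems \ref{main} and \ref{constant} give
\[
\frac{\E_n[g]}{S_n(mu)}\to\E\prod_j\prod_k\Big|1-\frac{x_j^2}{v_k^2}\Big|^u,
\]
uniformly for bounded $x$, and $S_n(mu)$ is of order $n^{e_*+m}$. In case (b), we have $t_j=t+x_j/N$ with $x_1=0$, $x$ bounded, and $t$ in a compact subset of $(0,\pi)$. Theorem \ref{main} and \eqref{Zexplicit} show that $N^{-\varrho m^2}\E_n[g]$ converges uniformly to the product of the two integrands in (b).

In both cases we integrate, let $n\to\infty$, and then enlarge the compact region of integration. The summable bound above shows that the remainder is negligible and that the limiting integrals are finite. \qed

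\end{document}
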